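\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H_\psi}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Dini}{\mathrm{Dini}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Sharp $C^{1,1}$ regularity of geodesics]{Sharp $C^{1,1}$ regularity of K\"ahler geodesics:\\ degenerate endpoints and big classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chu, Tosatti and Weinkove proved that the weak geodesic between two smooth K\"ahler potentials is $C^{1,1}$. We prove that the geodesic between any two $\omega$-plurisubharmonic functions of class $C^{1,1}$, however degenerate, is $C^{1,1}$ jointly in space and time for $0<t<1$, with $\ddot u\le C/(t(1-t))$. It is $C^{1,1}$ up to the boundary if the endpoints are strictly $\omega$-plurisubharmonic and $C^{2,\Dini}$. Examples on every compact K\"ahler manifold show that the exponent is optimal and that neither boundary hypothesis can be dropped. We also prove $C^{1,1}$ regularity of geodesics and envelopes on the ample locus of an arbitrary big class, with no nefness or rationality assumption.
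\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge1$, and let $\theta$ be a smooth closed real $(1,1)$-form. Write $dd^c=i\de\bar\de$ and $\theta_\vp=\theta+dd^c\vp$. A \emph{subgeodesic} is a function $w(x,t)$ on $X\times(0,1)$ such that $w(x,\Re\zeta)$ is plurisubharmonic (psh) with respect to the pullback of $\theta$. The \emph{geodesic} $u(x,t)=u_t(x)$ joining two $\theta$-psh functions $\vp_0,\vp_1$ is the supremum of the subgeodesics with $\limsup_{t\to j}w(\cdot,t)\le\vp_j$ for $j=0,1$. For $\theta=\omega$ and bounded endpoints, this is the usual weak solution of the homogeneous complex Monge--Amp\`ere equation (see \cite[\S2]{Da}). Dots denote $t$-derivatives, and $\nabla$ denotes real derivatives along $X$.

\subsection*{Previous results}

\emph{K\"ahler endpoints.} Building on work of Chen \cite{Ch} and B\l ocki \cite{Bl}, Chu, Tosatti and Weinkove \cite{CTW} proved that $u\in C^{1,1}(X\times[0,1])$ if $\vp_0,\vp_1$ are smooth and $\omega_{\vp_j}>0$. In general $u$ is not $C^2$ \cite{LV,DL}. The boundary estimate behind this theorem uses strict positivity and at least three derivatives of the endpoints. Recent statements assume $C^4$ bounds \cite[\S2]{Da} or $C^{3,\beta}$ bounds \cite[\S2.2]{LW}.

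\emph{Degenerate endpoints.} These arise naturally, since $\omega_{u_t}$ can degenerate even when the endpoints are K\"ahler \cite{XY}. The known second order estimates concern only the spatial directions. He \cite{He} bounded $\Delta u_t$ when $\Delta\vp_0$ and $\Delta\vp_1$ are bounded; see also \cite{DR}. Berman \cite{Be2} bounded $\nabla^2u_t$ for $C^{1,1}$ endpoints when $[\omega]$ is integral. Chu and McCleerey \cite[\S1]{CM} remark, without details, that He's result can be improved to $C^{1,1}$ regularity in the spatial directions, and note that this does not cover the time direction.

\emph{Big classes.} In \emph{nef} and big classes, Chu and McCleerey \cite{CM} proved that geodesics between K\"ahler currents with the same analytic singularities are $C^{1,1}$ off the singular set. Their method needs a quantitative positivity condition on the endpoints. Envelopes of smooth functions are known to be $C^{1,1}$ on the ample locus in K\"ahler classes \cite{To,CZ}, in nef and big classes \cite{CTW2}, and in integral big classes \cite{Be1}; see \cite{Mc} for prescribed singularities. In a general big class, the known result is a local bound on the Laplacian \cite{BD,DT}. For the \emph{nondegenerate} Monge--Amp\`ere equation, nefness was recently removed in \cite{GM}.

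\subsection*{New results}

A function is $C^{2,\Dini}$ if its second derivatives have a nondecreasing modulus of continuity $\varpi$ with $\int_0^1\varpi(r)\,dr/r<\infty$. This includes $C^{2,\alpha}$ for every $\alpha>0$.

\begin{mainthm}\label{A}
Let $\vp_0,\vp_1\in C^{1,1}(X)$ be $\omega$-psh, and let $u$ be the geodesic joining them.
\begin{enumerate}
\item We have $u\in C^{1,1}_\loc(X\times(0,1))$, and almost everywhere
\[
|\nabla^2u|\le C,\qquad |\nabla\dot u|\le\frac{C}{\sqrt{t(1-t)}},\qquad 0\le\ddot u\le\frac{C}{t(1-t)}.
\]
The constant $C$ depends only on $(X,\omega)$ and a bound for $\|\vp_0\|_{C^{1,1}}+\|\vp_1\|_{C^{1,1}}$.
\item If moreover $\vp_j\in C^{2,\Dini}$ and $\omega_{\vp_j}>0$ for $j=0,1$, then $u\in C^{1,1}(X\times[0,1])$.
\end{enumerate}
\end{mainthm}

Part (2) contains the main theorem of \cite{CTW}. Both parts are sharp in the following sense.

\begin{mainthm}\label{B}
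On every compact K\"ahler manifold $(X,\omega)$ there are:
\begin{enumerate}
\item $C^\infty$ $\omega$-psh endpoints such that, for every $\alpha\in(0,1)$, the geodesic is not in $C^{1,\alpha}(X\times[0,1])$ and satisfies no bound $\ddot u\le C(t(1-t))^{\alpha-1}$;
\item $C^2$ $\omega$-psh endpoints whose geodesic satisfies no bound $|\nabla\dot u|\le C(t(1-t))^{\alpha-1/2}$ with $\alpha>0$;
\item $C^2$ endpoints with $\omega_{\vp_j}>0$ whose geodesic is not in $C^{1,1}(X\times[0,1])$.
\end{enumerate}
\end{mainthm}

Now let $[\theta]$ be any big class. Fix a $\theta$-psh function $\psi\le0$ with $\theta_\psi\ge2\ve\omega$ for some $\ve>0$, which has analytic singularities along an analytic set $Z$ and is smooth on $\Omega=X\setminus Z$. One can choose $\psi$ so that $\Omega$ is the ample locus of $[\theta]$ \cite[Theorem 3.17]{Bo}. Put $d=\min(1,\operatorname{dist}(\cdot,Z))$, with $d\equiv1$ if $Z=\emptyset$. We use the analytic singularities only through the \L ojasiewicz inequalities
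\begin{equation}\label{loj}
C\log d-C\le\psi\le C^{-1}\log d+C .
\end{equation}
A \emph{weight} is a function $\Lambda=Cd^{-N}$ with $C\ge1$ and $N\ge0$. Let $\HH$ be the set of $\theta$-psh functions $\vp\in C^{1,1}_\loc(\Omega)$ such that $\vp\ge\psi-C$ for some constant $C$, and $|\nabla^2\vp|\le\Lambda$ on $\Omega$ for some weight $\Lambda$.

\begin{mainthm}\label{C}
In this setting the following hold.
\begin{enumerate}
\item If $f$ is the minimum of finitely many functions in $C^{1,1}(X)$, then the envelope $P(f)=\sup\{v\ \theta\text{-psh}:v\le f\}$ lies in $\HH$. In particular, it is $C^{1,1}_\loc$ on the ample locus.
\item Let $\vp_0,\vp_1\in\HH$, with $\vp_0-\vp_1$ bounded. Then $u_t\in\HH$ for all $t$, $u\in C^{1,1}_\loc(\Omega\times(0,1))$, and for some weight $\Lambda$
\[
|\nabla^2u|\le\Lambda,\qquad|\nabla\dot u|\le\frac{\Lambda}{t(1-t)},\qquad0\le\ddot u\le\frac{\Lambda}{t^2(1-t)^2}.
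\]
\item If in addition $\vp_0$ is $C^{2,\Dini}$ and $\theta_{\vp_0}>0$ near a point $x_0\in\Omega$, then $u$ is $C^{1,1}$ on a neighborhood of $(x_0,0)$ in $X\times[0,1]$. The same holds at $t=1$.
\end{enumerate}
\end{mainthm}

By (1), part (2) applies to $\vp_j=P(f_j)$ for any $f_0,f_1\in C^{1,1}(X)$. Taking $\psi=\vp_0-\sup\vp_0$, parts (2) and (3) remove the nefness assumption from \cite[Theorem 1.2]{CM}.

To my knowledge, Theorems \ref{A}--\ref{C} are new apart from the special cases listed above. In Theorem \ref{A}(1), the new assertions are those involving time derivatives; the spatial bound is the one proved in \cite{Be2} for integral classes and indicated in \cite{CM}.

\subsection*{Method}
We use no a priori estimates for Monge--Amp\`ere equations. As in Bedford and Taylor's work on the ball \cite{BT}, second differences are bounded by building competitors for an envelope. In place of automorphisms we use a three-point sup-convolution, with the penalty that Ishii and Lions \cite{IL} used to prove semiconcavity. We let its coefficient depend on the unknown function, in the spirit of the weak Bernstein method \cite{Ba} and of the test function of \cite{CTW}. The key point is that the penalty has a holomorphic scaling (Lemma \ref{pen}), which can be used to cancel its gradient. Time regularity then comes from strong concavity of the Legendre transform of $u$ in $t$. That transform is an envelope, as shown by Darvas and Rubinstein \cite{DR}.

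\subsection*{Standard facts}
We use the following.
\begin{itemize}
\item[(F1)] An upper semicontinuous (usc) function $w\not\equiv-\infty$ is $\theta$-psh if and only if $\theta_q(z_0)\ge0$ whenever a $C^2$ function $q$ touches $w$ from above at $z_0$ \cite[\S1]{EGZ}.
\item[(F2)] A $\theta$-psh function on $\Omega$ that is bounded above extends uniquely to $X$. Its values on $Z$ are its upper limits from $\Omega$.
\item[(F3)] If $w$ is a subgeodesic, then $\inf_tw(\cdot,t)$ is $\theta$-psh or identically $-\infty$. This is Kiselman's minimum principle \cite{Ki}.
\end{itemize}
For a continuous function $f\ge\psi-C$ on $\Omega$, let $P(f)$ be the largest $\theta$-psh function on $X$ that is at most $f$ on $\Omega$. By (F2), this is the usual envelope when $f$ is continuous on $X$. We write $B_r$ for the ball of radius $r$ about $0$ in $\C^n$.

\section{The penalty function}

Fix finitely many holomorphic charts $\kappa_\alpha:U_\alpha\to B_3$ such that the sets $\kappa_\alpha^{-1}(B_1)$ cover $X$. Fix a partition of unity $\chi_\alpha$ subordinate to these smaller sets. For three points $x,y,z$ in a chart, define $v,m\in\C^n$ by
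\[
x=z+m+v,\qquad y=z+m-v.
\]
Write $v_\alpha,m_\alpha$ for these vectors in the chart $\kappa_\alpha$. Near the diagonal $\{x=y=z\}\subset X^3$, set
\[
\rho(x,y,z)=\Big(\sum_\alpha\chi_\alpha(z)\big(|v_\alpha|^4+|m_\alpha|^2\big)\Big)^{1/2}.
\]
Using a cutoff, extend $\rho$ to a continuous function on $X^3$ that is smooth and positive off the diagonal.

\begin{lemma}\label{pen}
There are constants $\rho_0,C_0>0$ with the following properties.
\begin{enumerate}
\item If $z\in\kappa_\beta^{-1}(\overline B_2)$ and $\rho(x,y,z)\le\rho_0$, then $C_0^{-1}\rho\le|v_\beta|^2+|m_\beta|\le C_0\rho$.
\item Suppose $0<\rho(x_0,y_0,z_0)\le\rho_0$, and let $p$ be any $(1,0)$-covector at $z_0$. Then there are holomorphic maps $x(z),y(z)$ near $z_0$, with $x(z_0)=x_0$ and $y(z_0)=y_0$, such that $r(z)=\rho(x(z),y(z),z)$ satisfies, at $z_0$,
\begin{gather}
\de\log r=p,\qquad dd^c\log r\le C_0(\omega+r\,ip\wedge\bar p),\label{pen1}\\
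\tfrac12(x^*\theta+y^*\theta)\le\theta+C_0\,r\,(\omega+ip\wedge\bar p).\label{pen2}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the chart $\kappa_\beta$. Substitute $(v,m)=(\lambda v',\lambda^2m')$, where $\lambda\in\C$ is small and $|v'|^4+|m'|^2=1$. Let $\Phi=\kappa_\alpha\circ\kappa_\beta^{-1}$, and let $z$ be near $\operatorname{supp}\chi_\alpha$.

Replacing $\lambda$ by $-\lambda$ exchanges $x$ and $y$. So $v_\alpha$ is holomorphic and odd in $\lambda$, while $m_\alpha$ is holomorphic, even, and zero at $\lambda=0$. Hence $v_\alpha/\lambda$ and $m_\alpha/\lambda^2$ are holomorphic functions of $(z,\mu,v',m')$, where $\mu=\lambda^2$. At $\mu=0$ they equal
\[
\Phi'(z)v'\qquad\text{and}\qquad\Phi'(z)m'+\tfrac12\Phi''(z)(v',v'),
\]
and these do not vanish simultaneously. Therefore
\begin{equation}\label{scal}
\log\rho=\log|\mu|+E(z,\mu,v',m'),
\end{equation}
where $E$ is smooth for small $\mu$, including at $\mu=0$. By compactness, $E$ and its first two derivatives are uniformly bounded for $z\in\overline B_2$ and $|\mu|$ small. This proves (1).

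For (2), choose a chart with $z_0\in B_1$. Write the given triple in the above form, with $\lambda=\lambda_0>0$. Keep $v',m'$ fixed and set
\[
x(z)=z+\lambda^2m'+\lambda v',\qquad y(z)=z+\lambda^2m'-\lambda v',\qquad\lambda=\lambda_0e^{\ell(z)/2},
\]
where $\ell$ is complex affine and $\ell(z_0)=0$. By \eqref{scal}, $r(z_0)$ is comparable to $\lambda_0^2$, and at $z_0$
\[
\de\log r=(\tfrac12+\lambda_0^2E_\mu)\,d\ell+\de_zE .
\]
If $\rho_0$ is small, we can choose $\ell$ so that this equals $p$. Then $i\,d\ell\wedge d\bar\ell\le C(\omega+ip\wedge\bar p)$. The function $\log|\mu(z)|$ is pluriharmonic, and $z\mapsto(z,\mu(z))$ is holomorphic. Thus $dd^c\log r\le C(\omega+\lambda_0^4\,i\,d\ell\wedge d\bar\ell)$, which gives \eqref{pen1}.

Finally, write $\theta=dd^cg$ on the chart. As a function of $(z,\lambda)$, the expression $\frac12(g(x)+g(y))-g(z)$ is smooth, even in $\lambda$, and zero at $\lambda=0$. Its second derivatives of types $(z,z)$, $(z,\lambda)$ and $(\lambda,\lambda)$ are therefore $O(|\lambda|^2)$, $O(|\lambda|)$ and $O(1)$. So its Levi form is at most $C(|\lambda|^2\omega+i\,d\lambda\wedge d\bar\lambda)$. Since $d\lambda=\frac12\lambda\,d\ell$, this gives \eqref{pen2}.
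\end{proof}

\begin{lemma}\label{equiv}
Let $\vp$ be $\theta$-psh with $\psi-K\le\vp\le K$. If $\vp\in\HH$, then for some weight $\Lambda$
\begin{equation}\label{three}
\tfrac12(\vp(x)+\vp(y))\le\vp(z)+\Lambda(z)\rho(x,y,z)\qquad(x,y\in X,\ z\in\Omega).
\end{equation}
Conversely, if \eqref{three} holds for $x,y,z\in\Omega$, then $\vp\in\HH$ and $|\nabla\vp|+|\nabla^2\vp|$ is bounded by a weight. In both directions, the new weight depends only on the given one, on $K$, and on $(X,\omega,\theta,\psi)$.
\end{lemma}

\begin{proof}
By \eqref{loj}, $|\vp|$ is bounded by a weight. For small $c>0$, a weight varies by a bounded factor on the ball of radius $c\,d(z)$ about $z$. By interpolation on these balls, a weight bound for the Hessian of $\vp$, covariant or in coordinates, gives one for its gradient.

Let $\vp\in\HH$. If $x$ and $y$ lie in the ball just described, \eqref{three} follows from Taylor's formula and Lemma \ref{pen}(1). Otherwise $\rho\ge c'd(z)^2$, and \eqref{three} follows from $\psi-K\le\vp\le K$.

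Conversely, take $m=0$ in a chart. Then \eqref{three} gives $\de_e^2\vp\le C\Lambda$ as distributions, for every constant real unit vector $e$. Since $\vp$ is $\theta$-psh, we also have $\de_e^2\vp+\de_{ie}^2\vp\ge-C$. Hence $|\de_e^2\vp|\le C\Lambda$ for all $e$. So $\vp$ agrees almost everywhere with a $\theta$-psh function of class $C^{1,1}_\loc(\Omega)$, and therefore agrees with it everywhere on $\Omega$.
\end{proof}

\section{The three-point principle}

Fix $\delta>0$ with $\delta\theta\le\ve\omega$. Given $K\ge1$, put $\psi_1=(1+\delta)\psi-K-1$. On $\Omega$ we have
\begin{equation}\label{psi1}
\theta_{\psi_1}\ge\ve\omega,\qquad\text{and}\qquad s-\psi_1\ge1+\delta|\psi|\quad\text{whenever }s\ge\psi-K.
\end{equation}

\begin{proposition}\label{main}
Let $a,b\le K$ be $\theta$-psh, and let $f\ge\psi-K$ be continuous on $\Omega$. Suppose that, for some weight $\Lambda$,
\[
\tfrac12(a(x)+b(y))\le f(z)+\Lambda(z)\rho(x,y,z)\qquad(x,y\in X,\ z\in\Omega).
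\]
Then
\[
\tfrac12(a(x)+b(y))\le P(f)(z)+\Lambda'(z)\rho(x,y,z)\qquad(x,y\in X,\ z\in\Omega),
\]
for a weight $\Lambda'$ depending only on $K$, $\Lambda$ and $(X,\omega,\theta,\psi)$.
\end{proposition}

\begin{proof}
Let $h(\xi)=A\xi+A'+1-e^{-\xi}$ and $C_1=2K+1/\delta$. Choose first $A\ge2$ and then $A'\ge0$ so large that
\begin{equation}\label{choice}
A\ve\ge2C_0,\qquad e^{A'+A\delta|\psi|}\ge\Lambda,\qquad(C_1+1)e^{-A'}\le\min\Big(\rho_0,\frac1{C_0(A+1)^2}\Big).
\end{equation}
This is possible by \eqref{loj}. For $z\in\Omega$ and $s\in\mathbb R$, put
\[
\mathcal M(z,s)=\max_{x,y\in X}\Big[\tfrac12(a(x)+b(y))-s-\rho(x,y,z)\,e^{h(s-\psi_1(z))}\Big].
\]
Since $X$ is compact and $a,b$ are usc, the maximum is attained and is usc in $z$. As a function of $s$, it is continuous and strictly decreasing from $+\infty$ to $-\infty$. Its unique zero $s(z)$ is therefore usc in $z$, and $s(z)\le K$. Set
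\[
w=\max(s,\psi-K).
\]
By \eqref{psi1} and \eqref{choice}, $e^{h(f-\psi_1)}\ge\Lambda$. So $\mathcal M(z,f(z))\le0$, and hence $w\le f$.

It suffices to show that $w$ is $\theta$-psh on $\Omega$. Indeed, (F2) then gives $w\le P(f)$. The inequality $\mathcal M(z,w(z))\le0$ is the desired conclusion, because $e^{h(w-\psi_1)}\le e^{h(K-\psi_1)}$ is bounded by a weight.

Let $q\in C^2$ touch $w$ from above at $z_0\in\Omega$. By (F1), we must show that $\theta_q(z_0)\ge0$. If $w(z_0)=\psi(z_0)-K$, then $q$ touches $\psi-K$ from above, and we are done. So assume $w(z_0)=s(z_0)$, and let $(x_0,y_0)$ attain the maximum $\mathcal M(z_0,s(z_0))=0$. Taking $x=y=z$ shows that $\frac12(a+b)\le s$. So if $x_0=y_0=z_0$, then $q$ touches $\frac12(a+b)$ from above, and again we are done.

We may therefore assume that $r_0=\rho(x_0,y_0,z_0)>0$. Put $\xi=q-\psi_1$, and evaluate $h$ and its derivatives at $\xi$. At $z_0$ we have $\xi\ge1+\delta|\psi|$, and
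\[
r_0e^h=\tfrac12(a(x_0)+b(y_0))-w(z_0)\le2K+|\psi|\le C_1\xi .
\]
It follows that
\[
r_0+e^{-h}\le(C_1\xi+1)e^{-A\xi-A'}\le(C_1+1)e^{-A'}e^{-\xi}.
\]
Also $A\le h'\le A+1$ and $h''=-e^{-\xi}$. By \eqref{choice}, we get at $z_0$
\begin{equation}\label{small}
r_0\le\rho_0,\qquad C_0(r_0+e^{-h})+\frac{h''}{(h')^2}\le0 .
\end{equation}

Apply Lemma \ref{pen}(2) with $p=-h'\,\de\xi(z_0)$, and let $\Pi(z)=r(z)e^{h(\xi(z))}$. This choice of $p$ gives $\de\Pi(z_0)=0$. Moreover $dd^c\xi\le\theta_q-\ve\omega$ by \eqref{psi1}. Hence \eqref{pen1} gives, at $z_0$,
\begin{equation}\label{Pi}
dd^c\Pi=\Pi\,dd^c\log\Pi\le\Pi\Big[h'\theta_q+(C_0-A\ve)\omega+\Big(C_0r_0+\frac{h''}{(h')^2}\Big)ip\wedge\bar p\Big].
\end{equation}
Since $q\ge s$, we have
\[
\tfrac12\big(a(x(z))+b(y(z))\big)\le q(z)+\Pi(z)
\]
near $z_0$, with equality at $z_0$. The left side is $\frac12(x^*\theta+y^*\theta)$-psh. Use (F1), \eqref{pen2}, \eqref{Pi} and the identity $r_0=\Pi e^{-h}$. At $z_0$ we obtain
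\[
0\le(1+\Pi h')\theta_q+\Pi\Big[(C_0+C_0e^{-h}-A\ve)\omega+\Big(C_0(r_0+e^{-h})+\frac{h''}{(h')^2}\Big)ip\wedge\bar p\Big].
\]
The bracket is nonpositive by \eqref{choice} and \eqref{small}. So $\theta_q(z_0)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(1)]
Let $f=\min_jf_j$ and $a=b=P(f)$. For every $j$,
\[
\tfrac12(a(x)+b(y))\le\tfrac12(f_j(x)+f_j(y))\le f_j(z)+C\rho(x,y,z).
\]
Take the minimum over $j$, and apply Proposition \ref{main} and Lemma \ref{equiv}.
\end{proof}

\section{Interior estimates for geodesics}\label{int}

Let $\vp_0,\vp_1$ be as in Theorem \ref{C}(2), and let $L=\sup_\Omega|\vp_0-\vp_1|$. The setting of Theorem \ref{A} is the case $\theta=\omega$, $\psi=0$, $Z=\emptyset$. In that case all weights in this section are constants, controlled by $(X,\omega)$ and the $C^{1,1}$ norms of the endpoints.

Subgeodesics are convex in $t$. Using this for the upper bound, and explicit competitors for the lower bound, we get
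\[
\max\big(\vp_0-Lt,\ \vp_1-L(1-t)\big)\le u_t\le(1-t)\vp_0+t\vp_1 .
\]
The same bounds hold for the usc regularization of $u$, so $u$ is itself a subgeodesic. For $x\in\Omega$, the function $u(x,\cdot)$ is convex and $L$-Lipschitz on $[0,1]$. Put
\[
V_\tau=\inf_{0<t<1}(u_t-t\tau),\qquad f_\tau=\min(\vp_0,\vp_1-\tau).
\]
As in \cite{DR}, we have
\begin{equation}\label{leg}
V_\tau=P(f_\tau),\qquad u_t=\max_{|\tau|\le L}(V_\tau+t\tau)\quad\text{on }\Omega.
\end{equation}
Indeed, $V_\tau\le f_\tau$, and $V_\tau$ is $\theta$-psh by (F3). Conversely, $P(f_\tau)+t\tau$ is a competitor for $u$. The second identity is Legendre duality.

\subsection{Spatial derivatives}
Fix $K\ge1$ such that all $u_t$, and all $V_\tau$ and $f_\tau$ with $|\tau|\le L+1$, lie between $\psi-K$ and $K$. Let $|\tau_1|,|\tau_2|\le L+1$ and $\tau=\frac12(\tau_1+\tau_2)$. Applying \eqref{three} to $\vp_0$ and to $\vp_1$ gives
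\[
\tfrac12(V_{\tau_1}(x)+V_{\tau_2}(y))\le f_\tau(z)+\Lambda(z)\rho(x,y,z).
\]
By Proposition \ref{main}, after enlarging $\Lambda$,
\begin{equation}\label{joint}
\tfrac12(V_{\tau_1}(x)+V_{\tau_2}(y))\le V_\tau(z)+\Lambda(z)\rho(x,y,z).
\end{equation}
Choose $\tau_1,\tau_2$ to attain the maximum in \eqref{leg} at $(x,t)$ and $(y,t)$, and add $t\tau$ to both sides. This shows that $u_t$ satisfies \eqref{three} on $\Omega$. So does $V_\tau$, by taking $\tau_1=\tau_2$. By Lemma \ref{equiv}, these functions lie in $\HH$. After enlarging $\Lambda$ again,
\begin{equation}\label{space}
|\nabla u_t|+|\nabla^2u_t|+|\nabla V_\tau|+|\nabla^2V_\tau|\le\Lambda\qquad(0\le t\le1,\ |\tau|\le L+1).
\end{equation}
In particular, $u$ is locally Lipschitz on $\Omega\times[0,1]$.

\subsection{Strong concavity in $\tau$}
For $|\tau|\le L$ and $0<\sigma\le1$, define the following functions on $\Omega$:
\begin{equation}\label{not}
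a=V_{\tau-\sigma},\quad b=V_{\tau+\sigma},\quad W=\frac{a+b}2,\quad T=\frac{a-b}{2\sigma},\quad D=V_\tau-W.
\end{equation}
The function $\tau\mapsto V_\tau$ is concave, nonincreasing and $1$-Lipschitz. Hence $D\ge0$ and $0\le T\le1$.

At a fixed $x\in\Omega$, let $t(\tau)$ be minus the right derivative of $V_\tau(x)$ in $\tau$. It is nondecreasing in $\tau$, and it minimizes $u(x,t)-t\tau$ over $t\in[0,1]$. Wherever $t(\cdot)$ is differentiable, and so for almost every $\tau$,
\begin{equation}\label{lim}
T\to t(\tau),\qquad 2D/\sigma^2\to t'(\tau)\qquad\text{as }\sigma\to0 .
\end{equation}
The next lemma turns lower bounds for $D$ into upper bounds for $\ddot u$.

\begin{lemma}\label{dual}
Let $\Gamma>0$ be continuous on an open interval $I\subset(0,1)$. Suppose that $t'(\tau)\ge\Gamma(t(\tau))$ for almost every $\tau\in[-L,L]$ with $t(\tau)\in I$. Then $u(x,\cdot)\in C^{1,1}_\loc(I)$ and $\ddot u\le1/\Gamma$ on $I$.
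\end{lemma}

\begin{proof}
Let $t_1<t_2$ lie in $I$, and let $\tau_1\le\tau_2$ be subgradients of $u(x,\cdot)$ at these points. For $\tau_1<\tau<\tau_2$ we have $t(\tau)\in[t_1,t_2]$. Hence
\[
t_2-t_1\ge\int_{\tau_1}^{\tau_2}t'(\tau)\,d\tau\ge(\tau_2-\tau_1)\min_{[t_1,t_2]}\Gamma .\qedhere
\]
\end{proof}

\begin{lemma}\label{gain}
Let $\gamma$ be continuous on $\Omega$, with $\gamma\le\sigma\min(T,1-T)$. If $W+\gamma$ is $\theta$-psh on the open set $\{\gamma>D\}$, then $\gamma\le D$ on $\Omega$.
\end{lemma}

\begin{proof}
We have $W+\sigma T=a\le\vp_0$ and $W+\sigma(1-T)=b+\sigma\le\vp_1-\tau$. Hence $\max(W+\gamma,V_\tau)\le f_\tau$. This maximum is $\theta$-psh on $\{\gamma>D\}$, and it touches $V_\tau$ from above at every other point of $\Omega$. By (F1) and (F2) it is $\theta$-psh on $X$. So it is at most $P(f_\tau)=V_\tau$.
\end{proof}

\begin{lemma}\label{grad}
There is a weight $\Lambda_1$, independent of $\tau$ and $\sigma$, such that $\sigma^2\,i\de T\wedge\bar\de T\le\Lambda_1D\,\omega$.
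\end{lemma}

\begin{proof}
In a chart, apply \eqref{joint} with $x=z+v$ and $y=z-v$, where $|v|\le c\,d(z)$. Expand $a$ and $b$ at $z$ using \eqref{space}. For some weight $\Lambda_2$ we get
\[
\tfrac12\nabla(a-b)(z)\cdot v\le D(z)+\Lambda_2(z)|v|^2 .
\]
By the gradient bound in \eqref{space}, we may enlarge $\Lambda_2$ so that $v=\nabla(a-b)(z)/(4\Lambda_2(z))$ satisfies $|v|\le c\,d(z)$. This choice gives $|\nabla(a-b)|^2\le16\Lambda_2D$.
\end{proof}

\begin{proposition}\label{conc}
There is a weight $\Lambda_3$, independent of $\tau$ and $\sigma$, such that
\[
D\ge\sigma^2T^2(1-T)^2/\Lambda_3 .
\]
If $Z=\emptyset$, so that $\Lambda_3$ is a constant, then also $D\ge\sigma^2\min(T,1-T)/(8\Lambda_3)$.
\end{proposition}

\begin{proof}
With $\psi_1$ as in \eqref{psi1}, put
\[
\beta(T)=T^2(1-T)^2,\qquad\kappa=\eta\,e^{A(\psi_1-W)},\qquad\gamma=\sigma^2\kappa\,\beta(T).
\]
By \eqref{psi1}, $\kappa\le\eta e^{-A\delta|\psi|}$. Choose $A\ge1$ so that $\Lambda_1e^{-A\delta|\psi|}$ is bounded. Then choose $\eta>0$ so small that $2\Lambda_1\kappa\le A\ve$ and $(A+1)\kappa\le1$. With these choices, $\gamma\le\sigma\min(T,1-T)$, and $1/\kappa$ is bounded by a weight $\Lambda_3$.

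On the set $\{\gamma>D\}$ we have $0<T<1$, and Lemma \ref{grad} gives $i\de T\wedge\bar\de T\le\Lambda_1\kappa\beta\,\omega$. All functions involved are $C^{1,1}_\loc$ there, so we may compute almost everywhere. Since $(\log\beta)''\ge-2/\beta$,
\[
dd^c\log\gamma\ge A\Big(\ve\omega-\frac{\theta_a+\theta_b}2\Big)+\frac{\beta'}{\beta}\,\frac{\theta_a-\theta_b}{2\sigma}-2\Lambda_1\kappa\,\omega .
\]
Using $dd^c\gamma\ge\gamma\,dd^c\log\gamma$, we obtain
\[
\theta_{W+\gamma}\ge\tfrac12(1-A\gamma+\sigma\kappa\beta')\,\theta_a+\tfrac12(1-A\gamma-\sigma\kappa\beta')\,\theta_b+\gamma(A\ve-2\Lambda_1\kappa)\,\omega .
\]
All three coefficients are nonnegative, because $\gamma\le\kappa$ and $|\beta'|\le1$. Lemma \ref{gain} now gives the first assertion.

Next let $Z=\emptyset$, and take instead $\gamma=\sigma^2\min(T,1-T)/(8\Lambda_3)$. At points where $T=\frac12$, the first assertion says exactly that $\gamma\le D$. So $T\ne\frac12$ on $\{\gamma>D\}$. Locally on that set,
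\[
W+\gamma=\Big(\frac12\pm\frac{\sigma}{16\Lambda_3}\Big)a+\Big(\frac12\mp\frac{\sigma}{16\Lambda_3}\Big)b+\text{const},
\]
which is $\theta$-psh. Apply Lemma \ref{gain} again.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A}(1) and \ref{C}(2)]
The bound on $\nabla^2u$ is \eqref{space}. The bounds on $\ddot u$ follow from Proposition \ref{conc}, \eqref{lim} and Lemma \ref{dual}. Since $u$ is a subgeodesic, the matrix of measures
\[
\begin{pmatrix}\theta_{j\bar k}+u_{j\bar k}&\frac12\dot u_j\\[2pt] \frac12\dot u_{\bar k}&\frac14\ddot u\end{pmatrix}
\]
is semipositive. Its diagonal entries are locally bounded functions, so all its entries are. By the Cauchy--Schwarz inequality,
\begin{equation}\label{mixed}
|\nabla\dot u|^2\le C\Lambda\,\ddot u .
\end{equation}
Thus all real second derivatives of $u$ satisfy the stated bounds.
\end{proof}

\section{Regularity at the boundary}

We now prove Theorem \ref{C}(3). By symmetry it suffices to treat $t=0$. Theorem \ref{A}(2) then follows from this and Theorem \ref{A}(1), since $X\times[0,1]$ is compact.

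Write $\theta=dd^cg$ near $x_0$, and let $\dot u_0$ be the right derivative of $u$ at $t=0$. Let $y$ be a point near $x_0$, and translate the coordinates so that $y=0$. Let $Q$ be the pluriharmonic part of the second order Taylor polynomial of $g+\vp_0$ at $0$. Put
\[
R(x,t)=g(x)+u(x,t)-Q(x)-t\,\dot u_0(0),\qquad e(x)=\dot u_0(x)-\dot u_0(0).
\]
There are $c,r_0>0$ such that, on $B_{2r_0}$,
\begin{equation}\label{R}
R(x,0)\ge c|x|^2,\qquad dd^cR(\cdot,0)\ge c\,dd^c|x|^2,\qquad R(x,t)\ge R(x,0)+t\,e(x).
\end{equation}
Also $R(0,0)=0$ and $|e|\le2L$. All constants in Steps 1 and 2 are independent of $y$.

We call a function of $(x,t)$ psh if it is psh in $(x,\zeta)$, where $t=\Re\zeta$. The function $R$ is psh. It is also \emph{maximal}, in the following sense. Let $\Psi$ be continuous on a cylinder $\overline B\times[0,t_1]$ and psh inside. If $\Psi\le R$ on the boundary of the cylinder, then $\Psi\le R$ inside. Indeed, for any $\eta>0$, replacing $R$ by $\max(R,\Psi-\eta)$ in the cylinder produces a competitor for $u$.

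\subsection*{Step 1: $e(x)\ge-N|x|$ on $B_{r_0}$, for some constant $N$}
Let $\varpi$ be a Dini modulus for the Hessian of $R(\cdot,0)$, and let $r_k=2^{-k}r_0$. Shrink $r_0$, keeping $c$ fixed, so that
\begin{equation}\label{dini}
\frac4c\sum_{k\ge0}\varpi(r_k)\le\frac12 .
\end{equation}
Let $m_k=\sup_{|x|\le r_k}(-e(x))$, so that $0\le m_k\le2L$. By \eqref{R}, $R+m_kt\ge c|x|^2$ for $|x|\le r_k$. Define
\[
S_k=\min\big(R+m_kt,\ \tfrac c2r_k^2\big)\quad\text{for }|x|\le r_k,\qquad S_k=\tfrac c2r_k^2\quad\text{for }|x|\ge r_k .
\]
Then $S_k$ is constant near $|x|=r_k$, the function $R-S_k$ is psh, and $S_k\ge\frac c2\min(|x|^2,r_k^2)$.

Fix $j\ge1$ and a vector $h$ with $|h|\le r_j$. Put
\[
\Delta(x,t)=R(x,t)-R(x+h,t)-\ell(x),
\]
where $\ell$ is the real affine function for which $\Delta(\cdot,0)$ and its gradient vanish at $0$. By \eqref{space}, $|\Delta|\le C_2r_j$ on $\overline B_{r_0}\times[0,1]$ for some constant $C_2$. The Hessian of $\Delta(\cdot,0)$ has norm at most $\varpi(|h|)$. Its gradient at $x$ is
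\[
-\int_0^1\big(\nabla^2R(x+sh,0)-\nabla^2R(sh,0)\big)h\,ds,
\]
where derivatives are Euclidean. This has norm at most $|h|\varpi(|x|)$. Hence
\begin{equation}\label{Delta}
|\Delta(x,0)|\le\min\big(\varpi(r_j)|x|^2,\ r_j|x|\varpi(|x|)\big).
\end{equation}
Set
\[
\lambda_0=\frac{2C_2r_j}{cr_0^2},\qquad\lambda_k=\frac4c\,\frac{r_j}{r_k}\,\varpi(r_{k-1})\quad(1\le k\le j).
\]
By \eqref{dini}, there is a fixed $j_0$ such that $\sum_{k=0}^j\lambda_k\le1$ for $j\ge j_0$. For such $j$, the function
\[
\Psi=R-\sum_{k=0}^j\lambda_kS_k-\ell-C_2r_jt
\]
is psh. Indeed, up to an affine function it is a convex combination of $R$ and the $R-S_k$.

We claim that $\Psi(x,t)\le R(x+h,t)$ on the boundary of $\overline B_{r_0}\times[0,1]$. This amounts to $\Delta\le\sum\lambda_kS_k+C_2r_jt$, and all terms on the right are nonnegative.
\begin{itemize}
\item On $t=1$, the last term suffices.
\item On $|x|=r_0$, the term $\lambda_0S_0$ suffices.
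\item On $t=0$, use \eqref{Delta}. The term $\lambda_kS_k$ suffices for $r_k\le|x|\le r_{k-1}$, and $\lambda_jS_j$ suffices for $|x|\le r_j$.
\end{itemize}
By maximality, $\Psi(0,t)\le R(h,t)$ for all $t$, with equality at $t=0$. Differentiating at $t=0$ gives
\[
-e(h)\le\sum_{k=0}^j\lambda_km_k+C_2r_j .
\]
Take the supremum over $h$, and put $N_k=m_k/r_k$. We obtain
\[
N_j\le\frac4c\sum_{k=1}^j\varpi(r_{k-1})N_k+C\le\frac12\max_{k\le j}N_k+C\qquad(j\ge j_0).
\]
For $k<j_0$ we have $N_k\le2L/r_{j_0}$. Hence the $N_k$ are uniformly bounded, which proves Step 1.

\subsection*{Step 2: a quadratic upper bound}
We claim that there is $M\ge1$ such that, for all $y$ near $x_0$,
\begin{equation}\label{quad}
u(y,s)\le\vp_0(y)+s\,\dot u_0(y)+Ms^2\qquad(0\le s\le1).
\end{equation}
Choose $\nu>0$ with $c\nu^2/4\ge1+N\nu$. Since $u$ is Lipschitz in time, it suffices to treat $s>0$ with $2\nu s<r_0$. On $\overline B_{\nu s}\times[0,s]$, consider
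\[
\Psi(x,t)=R(x,0)+st-\frac{c\,t|x|^2}{2s}+\frac{c\nu^2t^2}4 .
\]
In its Levi matrix, the spatial block is at least $c/2$, the mixed vector has norm at most $c\nu/4$, and the last entry is $c\nu^2/8$. So $\Psi$ is psh.

We have $\Psi=R$ on $t=0$. On $|x|=\nu s$, Step 1 and \eqref{R} give
\[
\Psi\le R(x,0)+st(1-c\nu^2/4)\le R(x,0)-N\nu st\le R .
\]
However, $\dot\Psi(0,0)=s>0=e(0)$, so $\Psi\le R$ fails somewhere inside the cylinder. By maximality it must fail at some point $(x,s)$ of the top face.

Put $w=R(\cdot,s)-R(\cdot,0)$. At that point $x$ we have $w(x)\le(1+c\nu^2/4)s^2$. By Step 1, $w(2x)\ge-2N\nu s^2$. By \eqref{space}, the Hessian of $w$ is uniformly bounded. Therefore
\[
R(0,s)=w(0)\le2w(x)-w(2x)+C|x|^2\le Ms^2,
\]
which is \eqref{quad}.

\subsection*{Step 3: the bound on $\ddot u$}
Now take $y=x_0$. Choose $0<r\le r_0$ such that $cr^2\le1$ and \eqref{quad} holds at all points of $\overline B_r$. Put $F=g-Q$, so that $dd^cF=\theta$ and $F+\vp_0=R(\cdot,0)$. We use the notation \eqref{not}.

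At a given point, let $t_*\in[0,1]$ attain the infimum defining $a=V_{\tau-\sigma}$. Then $b\le a-2\sigma t_*$, so $t_*\le T$. Hence $a\ge\vp_0-(2L+1)T$, and $W=a-\sigma T\ge\vp_0-(2L+2)T$. It follows that, on $\overline B_r$,
\[
\Theta:=\tfrac c2r^2-(F+W)-(2L+4)T\le\tfrac c2r^2-c|x|^2-2T .
\]
So $\Theta_+=\max(\Theta,0)$ is at most $\frac12$, has compact support in $B_r$, and vanishes where $T\ge\frac14$. Extend it by zero to $\Omega$, and put
\[
\gamma=\min(\sigma T,\ \eta\sigma^2\Theta_+),\qquad\eta=\min\Big(\frac1{8M},\frac1{2L+5}\Big).
\]
Then $\gamma\le\sigma\min(T,1-T)$.

Consider a point where $\gamma>D$. It lies in $B_r$, and $\Theta>0$ there. Also $\sigma T>D$, which means $V_\tau<a\le\vp_0$. Hence $\tau>\tau_0$, where $\tau_0$ is the value of $\dot u_0$ at this point. By concavity in $\tau$ and \eqref{quad},
\[
2\sigma T\ge V_\tau-V_{\tau+\sigma}\ge V_{\tau_0}-V_{\tau_0+\sigma}\ge\sup_{0\le s\le1}(\sigma s-Ms^2)=\frac{\sigma^2}{4M}.
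\]
Therefore $\gamma=\eta\sigma^2\Theta$ on $\{\gamma>D\}$. On this set, $F+W+\gamma$ equals a constant plus
\[
\tfrac12\big(1-\eta\sigma^2-(2L+4)\eta\sigma\big)(F+a)+\tfrac12\big(1-\eta\sigma^2+(2L+4)\eta\sigma\big)(F+b),
\]
which is psh. By Lemma \ref{gain}, $D\ge\gamma$ everywhere.

Let $\sigma\to0$, and use \eqref{lim} and $V_\tau\le\vp_0$. For $x\in B_r$ and almost every $\tau\in[-L,L]$ with $t(\tau)>0$, we get
\[
t'(\tau)\ge2\eta\big(\tfrac c2r^2-R(x,0)-(2L+4)t(\tau)\big).
\]
For small $r',t_1>0$, the right side is at least $\eta cr^2/2$ when $x\in B_{r'}$ and $t(\tau)<t_1$. By Lemma \ref{dual}, $\ddot u$ is bounded on $B_{r'}\times(0,t_1)$. By \eqref{space} and \eqref{mixed}, so are all second derivatives of $u$. This set is convex, so $u$ is $C^{1,1}$ on its closure. This proves Theorems \ref{C}(3) and \ref{A}(2).\qed

\section{Sharpness}

In this section $\theta=\omega$. The examples come from applying the maximum principle along one holomorphic curve, an idea also used in \cite{LV,DL}. Example (3) rests on the failure of Hopf's lemma in $C^1$ domains; compare \cite{Bla} for the role of the Dini condition in the obstacle problem.

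\begin{lemma}\label{ex}
Let $f_0,f_1\in C^2$ and $f\in C^0$ be subharmonic near the disc $\{|z|\le3R\}\subset\C$, with $f\le\min(f_0,f_1)$. Let $G\Subset\{|z|<R\}$ be a domain on which $f$ is harmonic. Let $H\in C(\overline G)$ be harmonic on $G$, with $0<H<1$ there. Assume that
\[
(1-H)f_0+Hf_1=f\quad\text{on }\de G .
\]
Then there are $\omega$-psh functions $\vp_0,\vp_1\in C^2(X)$, a holomorphic embedding of $\{|z|<R\}$ in $X$, and $\eta>0$, such that the geodesic satisfies
\begin{equation}\label{leaf}
\dot u(z,H(z))=0,\qquad\eta\,(f_0-f)(z)=-\int_0^{H(z)}\dot u(z,t)\,dt\qquad(z\in G).
\end{equation}
Moreover, $u(z,\cdot)$ is constant if $|z|<R$ and $f_0(z)=f_1(z)=f(z)$. If $f_j$ is smooth, so is $\vp_j$. If $f_j$ has positive Laplacian, then $\omega_{\vp_j}>0$.
\end{lemma}

\begin{proof}
We may assume $R=1$. Take coordinates $x$ centered at a point of $X$, and a local potential $g$ of $\omega$ with $g(0)=0$. Let $\chi$ be a cutoff equal to $1$ near $0$. For small $c>0$, the function $\phi=10c\,\chi\log|x|$ satisfies $\omega_\phi>0$ on $X\setminus\{0\}$.

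Dilate the coordinates so that $\chi=1$ and $|g|\le c$ on $B_3$. Add a constant to $\phi$ so that $\phi=10c\log(|x|/\sqrt2)$ on $B_3$. Then $g+\phi\le-2c$ on $B_1$, and $g+\phi\ge2c$ on $B_3\setminus B_2$.

For $k\in\{f_0,f_1,f\}$, put $\tilde k(x)=k(x_1)+|x_2|^2+\dots+|x_n|^2$. Choose $\eta>0$ so that $|\eta\tilde k|\le c$ on $B_3$ in all three cases. Let $\widetilde\max$ be a regularized maximum that agrees with $\max$ when its arguments differ by at least $c$. Define
\[
\mathcal E(k)=\widetilde\max(\eta\tilde k,\ g+\phi)-g\quad\text{on }B_3,\qquad\mathcal E(k)=\phi\quad\text{elsewhere}.
\]
These functions are $\omega$-psh, and $g+\mathcal E(k)=\eta\tilde k$ on $B_1$. The endpoints $\vp_j=\mathcal E(f_j)$ have the stated regularity and positivity. Since $\mathcal E(f)\le\min(\vp_0,\vp_1)$, we have $\mathcal E(f)\le u_t$. Identify $z$ with $(z,0,\dots,0)$. Then
\[
\eta f(z)\le g(z)+u(z,t)\le\eta\big((1-t)f_0(z)+tf_1(z)\big)\qquad(|z|<1).
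\]
This proves the claim about points where $f_0=f_1=f$.

Locally on $G$, $H$ is the real part of a holomorphic function. Hence $g(z)+u(z,H(z))-\eta f(z)$ is subharmonic on $G$. It is continuous and nonnegative on $\overline G$, and it vanishes on $\de G$. So it vanishes identically. Thus $g(z)+u(z,\cdot)$ attains its minimum $\eta f(z)$ at the interior point $t=H(z)$. Since $u$ is $C^1$ for $0<t<1$ by Theorem \ref{A}(1), this gives \eqref{leaf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(1) and (2)]
Write $\zeta=s+iy$, and let $\beta_j=1+1/j$ for $j\ge1$. Consider the function equal to $\cos(\beta_jy)$ for $|y|\le\pi/(2\beta_j)$ and to $0$ elsewhere. Mollifying it gives a smooth function $k_j\ge0$, supported in $(-\pi/2,\pi/2)$, with $k_j(0)>0$ and $k_j''+\beta_j^2k_j\ge0$. Choose $c_j>0$ with $\sum_jc_j\|k_j\|_{C^l}<\infty$ for every $l$. Set
\[
v(\zeta)=\sum_jc_je^{-\beta_js}k_j(y)\qquad(s>0).
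\]
This function is smooth, nonnegative and subharmonic, and it vanishes for $|y|\ge\pi/2$. Each of its derivatives is $O(e^{-s})$. On the other hand, since $\beta_j\to1$,
\begin{equation}\label{slow}
\text{there is no }\alpha>0\text{ with }v(s)=O(e^{-(1+\alpha)s})\text{ as }s\to+\infty .
\end{equation}

Let $\Sigma=\{s>10,\ |y|<\pi/2\}$. Let $H$ be the bounded harmonic function on $\Sigma$ with boundary values $\max(11-s,0)$. Then $(1-H)v=0$ on $\de\Sigma$. By reflection, $H\le C\cos y$ on the segment $s=12$. By the maximum principle, $H\le Ce^{-s}\cos y$ for $s\ge12$.

(1) Put $z=1/\zeta$. On $\{|z|<\frac12\}$, let $f_0(z)=v(1/z)$ for $\Re z>0$, and $f_0=0$ otherwise. On the support of $v$ we have $s\ge1/|z|-\pi/2$. So $f_0$ is smooth and subharmonic, and it vanishes to infinite order at $0$. Apply Lemma \ref{ex} with $f_1=f=0$, with $R=\frac18$, and with $G$ the image of $\Sigma$.

Suppose that $u\in C^{1,\alpha}(X\times[0,1])$, or that $\ddot u\le C(t(1-t))^{\alpha-1}$. In either case, the first identity in \eqref{leaf} gives $|\dot u(z,t)|\le CH(z)^\alpha$ for $0<t\le H(z)\le\frac12$. The second identity then gives $v\le CH^{1+\alpha}\le Ce^{-(1+\alpha)s}$ for large $s$. This contradicts \eqref{slow}.

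(2) Put instead $z=e^{-\zeta/2}$. On the unit disc, let $f_0(z)=v(\zeta)$ for $|\arg z|<\pi/2$, and $f_0=0$ otherwise. Thus
\[
f_0=\sum_jc_j|z|^{2\beta_j}k_j(-2\arg z).
\]
Each term is $C^2$ because $2\beta_j>2$, and the series converges in $C^2$. Apply Lemma \ref{ex} as before. At $z=0$ we have $f_0=f_1=f$, so $\dot u(0,t)=0$.

A bound $|\nabla\dot u|\le C(t(1-t))^{\alpha-1/2}$ would therefore give $|\dot u(z,t)|\le C|z|t^{\alpha-1/2}$ for $t\le\frac12$. By \eqref{leaf}, $v\le C|z|H^{\alpha+1/2}\le Ce^{-(1+\alpha)s}$ for large $s$. This again contradicts \eqref{slow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(3)]
Near $z=1$, write $\zeta=\log z$ and $l=\log(1/|\zeta|)$. Let $\chi$ be a cutoff supported in $\{|\zeta|<\frac12\}$ and equal to $1$ near $0$. For small $c>0$, put
\[
q=\log|z|-c\,\chi(\zeta)\frac{|\zeta|}{l},\qquad J(s)=\frac{e^{2s}-1}2-s .
\]
The function $J$ is nonnegative, decreasing for $s\le0$ and increasing for $s\ge0$. Also $J(s)\sim s^2$ as $s\to0$. Define
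\[
f_0=\log|z|+J(q),\qquad f_1=\log|z|+J(\log|z|-1)=\tfrac12(e^{-2}|z|^2+1).
\]
Off the support of $\chi$ we have $f_0=\frac12(|z|^2-1)$, so $f_0$ extends smoothly across $z=0$. The function $|\zeta|/l$ is $C^1$, and its Hessian is $O(1/(|\zeta|l))$. Since $J'(q)=O(|\zeta|)$, it follows that $f_0$ is $C^2$, and that $f_0\to\frac12(|z|^2-1)$ in $C^2$ as $c\to0$.

Fix $c$ so small that $f_0$ has positive Laplacian, that $q\ge\log|z|-1$, and that $q$ is strictly increasing along rays from the origin. Then $G=\{q>0,\ |z|<e\}$ is an annular domain bounded by two Jordan curves. Define
\[
f=f_0\ \text{ on }\{q\le0\},\qquad f=\log|z|\ \text{ on }G,\qquad f=f_1\ \text{ on }\{|z|\ge e\}.
\]
This function is continuous, and it is subharmonic off $\overline G$. It is at least $\log|z|$ everywhere, with equality on $\overline G$. So it is subharmonic on $\C$. The monotonicity properties of $J$ give $f\le\min(f_0,f_1)$.

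Let $H$ be harmonic on $G$, equal to $0$ on $\{q=0\}$ and to $1$ on $\{|z|=e\}$. Lemma \ref{ex}, with $R=3$, gives $C^2$ endpoints with $\omega_{\vp_j}>0$.

On $\overline G$ near $\zeta=0$ we have $\Re\zeta\ge c|\zeta|/l$, and so $|\arg\zeta|\le\pi/2-c/l$. We also have $|\arg\log(1/\zeta)|\le\pi/(2l)$. Hence, for small $r$, the harmonic function
\[
H_0=\Re\frac{\zeta}{(\log(1/\zeta))^{c/\pi}}
\]
is positive on $\overline G\cap\{0<|\zeta|\le r\}$. By the maximum principle, $H\le CH_0$ there.

Thus $H=o(s)$ for real $\zeta=s\to0^+$, while $f_0-f=J(q)\sim s^2$. If $u$ were in $C^{1,1}(X\times[0,1])$, then \eqref{leaf} would give $f_0-f\le CH^2=o(s^2)$. This is a contradiction.
\end{proof}

\end{document}
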